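\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,tikz-cd,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Herm}{\mathrm{Herm}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Stokes Matrices and Periods of Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first write the characteristic polynomials of the corners of the monodromy
matrix of a Hermitian confluent hypergeometric system as infinite products of
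recursion matrices. We then combine this formula with an adiabatic invariant of
the isomonodromy flow to prove the conjecture of Alekseev, Neitzke, Xu and Zhou
that the WKB exponents of the Stokes matrices are periods of the spectral curve.
The result holds in every rank, for every regular real irregular term, and for
an open set of residues of full measure.
\end{abstract}

\section{Introduction}

Let us fix $n\ge2$, a real matrix $u=\diag(u_1,\dots,u_n)$ with
$u_1<\dots<u_n$, and a Hermitian $n\times n$ matrix $A$. For a small parameter
$\ep>0$, consider the confluent hypergeometric system
\begin{equation}\label{sys}
\ep\frac{dF}{dz}=\frac{\ii}{2\pi}\Big(u+\frac Az\Big)F .
\end{equation}
Its Stokes matrices at $z=\infty$ are an upper triangular matrix
$S=S(u,A,\ep)$ and its adjoint $S^\dagger$. Its spectral curve and one-form are
\[
\Sigma(u,A)=\{(z,\mu)\in\C^*\times\C:\ p_{u,A}(z,\mu)=0\},\qquad
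p_{u,A}=\det(\mu-A-zu),\qquad \omega=\frac{\mu\,dz}{2\pi\ii z}.
\]
We write $X^{(k)}$ for the upper left $k\times k$ corner of a matrix $X$. For
$1\le i\le k\le n$, let $\Delta^{(k)}_i(S)$ be the minor with rows $1,\dots,i$
and columns $k-i+1,\dots,k$.

The map $A\mapsto S$ linearizes the dual Poisson Lie group of $U(n)$
\cite{Boalch}, and the limit $\ep\to0$ is related to its tropicalization
\cite{ALL,APS}. Exact WKB analysis predicts that monodromy data grow like
exponentials of periods \cite{GMN}. In rank greater than two this is hard to
justify, because Stokes lines cross and create new ones; see \cite{KNPS,Simpson}
for general results and questions. For the system \eqref{sys}, Alekseev,
Neitzke, Xu and Zhou \cite{ANXZ} conjectured that, for generic data,
\begin{equation}\label{conj}
\lim_{\ep\to0}\ep\log|\Delta^{(k)}_i(S)|\quad
\text{exists and is half a period of $\omega$ on $\Sigma(u,A)$.}
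\end{equation}
(Their normalizations of $z$ and $\omega$ differ slightly from ours.) They
proved the corresponding statement on the caterpillar line, that is, in the
limit $(u_{k+1}-u_k)/(u_k-u_{k-1})\to\infty$. There the curve degenerates and
the Stokes matrices have a closed formula \cite{Xu}. Near that line they
proposed explicit cycles, and for $n\le3$ they derived the asymptotics from the
predictions of spectral networks. See \cite[\S1.5]{Xu26} for a recent account.
To our knowledge, \eqref{conj} has been open for every $n\ge3$ at any
nondegenerate $u$.

This paper has two aims. One is to prove \eqref{conj} for all $n$ and all $u$.
The other is to show that the infinite matrix products of Tang and Xu \cite{TX}
give access to WKB limits without any analysis of Stokes lines.

\subsection{WKB Exponents as Periods}

Put $M=S^\dagger S$. Define real numbers $\rho^{(k)}_1\ge\dots\ge\rho^{(k)}_k$
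by requiring that $e^{\rho^{(k)}_j/\ep}$ are the eigenvalues of $M^{(k)}$. Let
$b^{(k)}_1\ge\dots\ge b^{(k)}_k$ be the eigenvalues of $A^{(k)}$. An array
$(c^{(k)}_j)_{1\le j\le k\le n}$ \emph{has margin $\delta$} if
\[
c^{(k)}_j-c^{(k-1)}_j\ge\delta,\qquad c^{(k-1)}_j-c^{(k)}_{j+1}\ge\delta
\qquad(1\le j<k\le n),
\]
and it \emph{strictly interlaces} if this holds for some $\delta>0$. A class
$\gamma\in H_1(\Sigma,\Z)$ is \emph{odd} if the involution
$(z,\mu)\mapsto(\bar z,\bar\mu)$ sends it to $-\gamma$. The periods of $\omega$
over odd classes are real.

\begin{thm}\label{main}
For every $n$ and $u$ there is an open set $\Omega_u$ of Hermitian matrices,
with complement of measure zero, that has the following property. Each point of
$\Omega_u$ has a neighbourhood $U$ over which $\Sigma(u,A)$ is smooth and
carries continuous families of odd classes $\gamma^{(k)}_j$, $1\le j\le k\le n$.
Their periods $I^{(k)}_j=\oint_{\gamma^{(k)}_j}\omega$ strictly interlace, and
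as $\ep\to0$, uniformly on $U$,
\begin{align}
\rho^{(k)}_j&=I^{(k)}_j+O(\ep),\label{eig}\\
\ep\log|\Delta^{(k)}_i(S)|&=\tfrac12\big(I^{(k)}_1+\dots+I^{(k)}_i\big)+O(\ep).
\label{minor}
\end{align}
\end{thm}

The interlacing inequalities, written in terms of the right-hand sides of
\eqref{minor}, are the rhombus inequalities of \cite{ANXZ}. The next result
shows that they are the only constraints, and extends \eqref{conj} to all
rational coordinates on the space of Stokes matrices.

\begin{cor}\label{cor}
Fix $u$.
\begin{enumerate}
\item For each $R>0$, the maps $A\mapsto(I^{(k)}_j)$ and $A\mapsto(b^{(k)}_j)$
send Lebesgue measure on $\Herm_R=\{A=A^\dagger:\|A\|\le R\}$ to the same
measure. In particular, the arrays $(I^{(k)}_j)$ are dense in the cone of
interlacing arrays.
\item For almost every $A$ and every nonzero rational function $f$ on upper
triangular matrices, there is an odd class $\gamma$ with
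$\lim_{\ep\to0}\ep\log|f(S)|=\frac12\oint_\gamma\omega$.
\end{enumerate}
\end{cor}

\subsection{Corners of the Monodromy as Infinite Products}

Adding a scalar to $u$ does not change $S$, and changes $\omega$ by an exact
form. So from now on we assume $u_1>0$.

Tang and Xu \cite{TX} obtain the entries of Stokes matrices as normalized
infinite products of the recursion matrices that generate the coefficients of
series solutions. They also study the bilateral products as connection matrices
of difference systems. In our normalization their recursion matrix $L_0$ is
\[
L(\mu)=u^{-1}(\mu-A).
\]
Its eigenvalues are the roots $z$ of $p_{u,A}(z,\mu)$. We apply their idea to
corner minors.

\begin{pro}\label{prod}
Let $x\in\R$ not be an eigenvalue of $A^{(k)}$, and put $\mu_m=x+2\pi\ii\ep m$.
Then
\begin{equation}\label{prodformula}
\lim_{N\to\infty}
\frac{\det\big(L(\mu_{N-1})\cdots L(\mu_{-N})\big)^{(k)}}
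{\prod_{m=-N}^{N-1}\det L(\mu_m)^{(k)}}
=\frac{\det\big(M^{(k)}-e^{x/\ep}\big)}{\det\big(e^{A^{(k)}/\ep}-e^{x/\ep}\big)} .
\end{equation}
\end{pro}

On the left, $\ep$ appears only as a step size. If $L$ has a dominant
$k$-dimensional invariant subspace along the line $\re\mu=x$, the logarithm of
the product is close to a Riemann sum for a period. This happens near the
caterpillar line. For $R\ge1\ge\delta>0$, let $\K(R,\delta)$ be the compact set
of $A\in\Herm_R$ whose array $(b^{(k)}_j)$ has margin $\delta$. Put
\[
\kappa=\kappa(u)=\max_{k<n}\frac{u_k}{u_{k+1}},\qquad r_k=(u_ku_{k+1})^{-1/2}.
\]
Up to a shift of $u$, the caterpillar limit is $\kappa\to0$.

\begin{thm}\label{cat}
There is $\kappa_0=\kappa_0(n,R,\delta)>0$ such that the following holds for
$\kappa(u)\le\kappa_0$ and $A\in\K(R,\delta)$. For $k<n$, exactly one branch of
$\Sigma(u,A)$ over the circle $|z|=r_k$ satisfies $|\mu-b^{(k)}_j|<\delta/2$.
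Let $\gamma^{(k)}_j$ be the counterclockwise lift of the circle to this branch.
Let $\gamma^{(n)}_j$ be a small counterclockwise loop around the puncture
$(0,b^{(n)}_j)$. Then $I^{(k)}_j=b^{(k)}_j+O(\sqrt\kappa)$, and \eqref{eig} and
\eqref{minor} hold uniformly on $\K(R,\delta)$.
\end{thm}

These are the cycles that vanish on the caterpillar line, as proposed in
\cite{ANXZ}. For a general $u$, the cycles of Theorem \ref{main} are obtained by
transporting them along a family of curves on which the real parts of all
periods are constant. The idea that such families govern isomonodromic
deformations with a small parameter goes back to Boutroux, and is developed in
the Whitham theory of \cite{Krichever,Takasaki}. We prove a uniform version with
error $O(\ep)$. It needs no nonresonance condition, because the first correction
to a period is an explicit geometric phase in the sense of \cite{Berry}.

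\subsection{Outlook: Phases and Non-Hermitian Residues}

We treat only the absolute values of Stokes data, and only generic $A$. We do
not address the further conjecture of \cite{ANXZ} that relates the rhombus
inequalities to finite webs. The identity behind Lemma \ref{adiabatic} also
holds for complex $u$ and $A$. In that case, however, the isomonodromy flow has
poles, and our compactness arguments do not apply.

\medskip
The paper is organized as follows. Section \ref{s2} collects what we need about
Stokes matrices. Section \ref{s3} proves Proposition \ref{prod} and computes the
WKB limit of the product. Section \ref{s4} follows the periods along the
isomonodromy flow. Section \ref{s5} proves the theorems and the corollary. The
main dependencies are shown below.
\begin{center}
\begin{tikzcd}[row sep=small]
\text{Prop.~\ref{prod}}\arrow[r]&\text{Prop.~\ref{wkb}}\arrow[r]&
\text{Thm.~\ref{cat}}\arrow[d]&\text{Lem.~\ref{sing}}\arrow[l]\\
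\text{Lem.~\ref{immersion}}\arrow[r]&\text{Prop.~\ref{shadow}}\arrow[r]&
\text{Thm.~\ref{main}}\arrow[r]&\text{Cor.~\ref{cor}}\\
\text{Lem.~\ref{adiabatic}}\arrow[ru]\arrow[r]&
\text{Prop.~\ref{exist}}\arrow[ru]&\text{Lem.~\ref{codim}}\arrow[l]&
\end{tikzcd}
\end{center}

\section{Monodromy Data of the Hermitian System}\label{s2}

\subsection{Stokes Matrices and Isomonodromy}

Let $[A]$ be the diagonal part of $A$, and put
$F^0(z)=e^{\ii uz/2\pi\ep}z^{\ii[A]/2\pi\ep}$. We use the following standard
facts.

\begin{pro}[\cite{Balser,Boalch,JMU}]\label{basic}\leavevmode
\begin{enumerate}
\item There are unique solutions $F_+$ and $F_-$ of \eqref{sys} such that
$F_\pm(F^0)^{-1}=1+O(1/z)$ as $z\to\infty$ in closed subsectors of
$-\pi<\arg z<\pi$ and $-2\pi<\arg z<0$, respectively.
\item The matrix $S$ defined by $F_+=F_-e^{-[A]/2\ep}S$ is upper triangular with
diagonal $e^{[A]/2\ep}$. One has $F_+(ze^{-2\pi\ii})=F_+(z)M$ with
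$M=S^\dagger S$, and $M$ is conjugate to $e^{A/\ep}$.
\item Let $u(t)$ be a smooth path with $u_1<\dots<u_n$. Then $S(u(t),A(t),\ep)$
is constant along the solutions of
\begin{equation}\label{iso}
\dot A=\frac{\ii}{2\pi\ep}[W,A],\qquad
W_{ab}=\frac{\dot u_a-\dot u_b}{u_a-u_b}A_{ab}\quad(a\ne b),\qquad W_{aa}=0 .
\end{equation}
\end{enumerate}
\end{pro}

Since $W$ is Hermitian, the flow \eqref{iso} moves $A$ in its unitary conjugacy
class, and so exists along the whole path. It preserves Lebesgue measure.
Indeed, $\dot A_{aa}=0$, and $A_{ab}$ enters $\dot A_{ab}$ only through a purely
imaginary multiple of itself, so the divergence vanishes.

Put $H(z)=A+zu$ and $Q(z)=W+z\dot u$. From $[u,W]=[\dot u,A]$ we get
$[Q,H]=[W,A]$, hence
\begin{equation}\label{lax}
\dot H=\frac{\ii}{2\pi\ep}[Q,H]+z\dot u .
\end{equation}
The first term does not change $p_{u,A}$. So for any smooth function $f(u,A)$
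that depends only on $u$ and $p_{u,A}$,
\begin{equation}\label{slow}
\frac{d}{dt}f(u(t),A(t))=\partial_uf\cdot\dot u ,
\end{equation}
where $\partial_u$ is taken at fixed $A$. The right-hand side does not involve
$\ep$.

\subsection{Minors and Singular Values}

Since $S$ is upper triangular, $M^{(k)}=(S^{(k)})^\dagger S^{(k)}$. The singular
values of $S^{(k)}$ are therefore $e^{\rho^{(k)}_j/2\ep}$. The next lemma is a
converse form of the comparison between minors and singular values in
\cite{ALL,APS}.

\begin{lem}\label{sing}
Let $S$ be invertible and upper triangular, and let
$\sigma^{(k)}_1\ge\dots\ge\sigma^{(k)}_k$ be the singular values of $S^{(k)}$.
Suppose that $\sigma^{(k-1)}_j\le q\sigma^{(k)}_j$ and
$\sigma^{(k)}_{j+1}\le q\sigma^{(k-1)}_j$ for all $j<k$. Then, as $q\to0$,
\[
|\Delta^{(k)}_i(S)|=\sigma^{(k)}_1\cdots\sigma^{(k)}_i\,(1+O(q)).
\]
\end{lem}

\begin{proof}
Let $x^{(k)}_j$ and $y^{(k)}_j$ be the right and left unit singular vectors of
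$S^{(k)}$. Since $\|S^{(k)}x^{(k-1)}_a\|=\sigma^{(k-1)}_a$, we have
\[
|\langle x^{(k-1)}_a,x^{(k)}_j\rangle|\le\sigma^{(k-1)}_a/\sigma^{(k)}_j\le q
\qquad(j\le a).
\]
So the unitary matrix that relates the bases
$(e_k,x^{(k-1)}_1,\dots,x^{(k-1)}_{k-1})$ and $(x^{(k)}_1,\dots,x^{(k)}_k)$ is
triangular up to $O(q)$. It is therefore diagonal up to $O(q)$. By induction,
$x^{(k)}_j=e_{k+1-j}+O(q)$ up to a phase.

The matrix $S^{-1}$ satisfies the same hypotheses, and the same argument gives
$y^{(k)}_j=e_j+O(q)$ up to a phase. Finally,
\[
\wedge^iS^{(k)}=\sigma^{(k)}_1\cdots\sigma^{(k)}_i
\Big((y^{(k)}_1\wedge\dots\wedge y^{(k)}_i)
(x^{(k)}_1\wedge\dots\wedge x^{(k)}_i)^\dagger+O(q^2)\Big),
\]
and the claim follows by taking the entry $\Delta^{(k)}_i$.
\end{proof}

\section{The Difference System and Its WKB Limit}\label{s3}

\subsection{The Bilateral Infinite Product}

We pass to the difference system by the classical Mellin transform.

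\begin{proof}[Proof of Proposition \ref{prod}]
Here $\ep$ is fixed. Let $\mathcal H$ be the contour that comes from $\infty$
along $\arg z=\pi/2$, turns clockwise around $0$, and returns along
$\arg z=-3\pi/2$. Since $u_1>0$, the function $F_+$ decays exponentially on both
rays. It is bounded on them near $0$, because the exponents there are purely
imaginary. Define
\[
\Phi_+(\sigma)=\int_0^{\ii\infty}F_+(z)z^{\sigma-1}dz\quad(\re\sigma>0),\qquad
\Phi_-(\sigma)=\int_{\mathcal H}F_+(z)z^{\sigma-1}dz\quad(\sigma\in\C).
\]
Integration by parts gives
$\Phi_-(\sigma+1)=L(2\pi\ii\ep\sigma)\Phi_-(\sigma)$. Collapsing $\mathcal H$
gives $\Phi_-(\sigma)=\Phi_+(\sigma)(e^{-2\pi\ii\sigma}M-1)$ for $\re\sigma>0$.
With $s=x/2\pi\ii\ep$ and $P_N=L(\mu_{N-1})\cdots L(\mu_{-N})$, we obtain
\begin{equation}\label{exact}
P_N\,\Phi_-(s-N)=\Phi_+(s+N)\,(e^{-x/\ep}M-1).
\end{equation}

Replace $F_+$ by $F^0$ in the integrals $\Phi_\pm(s\pm N)$, and call the results
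$\diag(g^\pm_1,\dots,g^\pm_n)$. Put $c_j=u_j/2\pi\ep$. The numbers
$s+\ii A_{jj}/2\pi\ep$ are purely imaginary, so the integrals of Euler and
Hankel give
\[
|g^+_j|\asymp c_j^{-N}(N-1)!,\qquad |g^-_j|\asymp c_j^{N}/N!\qquad(N\to\infty).
\]
We claim that
\begin{equation}\label{darboux}
\Phi_\pm(s\pm N)=(1+O(1/N))\diag(g^\pm_1,\dots,g^\pm_n).
\end{equation}
For $\Phi_+$, this follows from the bound
$\|(F_+-F^0)e_j\|\le Ce^{-c_j|z|}/|z|$ on the ray $\arg z=\pi/2$.

For the $j$-th column of $\Phi_-$, take the circular part of $\mathcal H$ to
have radius $N/c_j$. On the arc $-3\pi/4\le\arg z\le-\pi/4$ we have
$\|(F_+-F^0)e_j\|\le CN^{-1}e^{-c_j\im z}$. This arc contributes an error
\[
O\big(N^{-1}(c_j/N)^Ne^NN^{-1/2}\big)=O(|g^-_j|/N).
\]
On the rest of $\mathcal H$, both $F_+e_j$ and $F^0e_j$ are $O(e^{N/\sqrt2})$.
To see this for $\arg z\le-3\pi/4$, write $F_+e_j$ as a combination of the
$F_-e_a$ with $a\le j$, and use $0<c_a\le c_j$. The contribution of this part is
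exponentially smaller than $|g^-_j|$. This proves \eqref{darboux}.

By \eqref{exact} and \eqref{darboux},
\[
P_N=(1+O(1/N))\,\diag(g^+_j)\,(e^{-x/\ep}M-1)\,\diag(g^-_j)^{-1}\,(1+O(1/N)).
\]
Take the $k$-th exterior power. Since $c_k<c_{k+1}$, all entries of the product
of the three middle factors, except the one with rows and columns $1,\dots,k$,
are exponentially smaller than $\prod_{j\le k}|g^+_j/g^-_j|$. Hence
\[
\det P_N^{(k)}=\prod_{j\le k}\frac{g^+_j}{g^-_j}\cdot
\Big(\det(e^{-x/\ep}M^{(k)}-1)+o(1)\Big).
\]
Now apply this formula to the $k\times k$ system with data $(u^{(k)},A^{(k)})$.
It has the same $g^\pm_j$, its recursion matrix is $L^{(k)}$, and its monodromy
is conjugate to $e^{A^{(k)}/\ep}$. Dividing the two formulas gives
\eqref{prodformula}.
\end{proof}

\subsection{The WKB Limit of the Product}

Fix $k<n$ and write, in blocks of sizes $k$ and $n-k$,
\[
A=\begin{pmatrix}A'&B\\B^\dagger&A''\end{pmatrix},\qquad u=\diag(u',u'').
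\]
We abbreviate $b^{(k)}_j$, $\rho^{(k)}_j$ and $p_{u,A}$ to $b_j$, $\rho_j$ and
$p$.

\begin{lem}\label{roots}
There is $C=C(n,R)$ such that the following holds for small $\kappa$, for
$A\in\Herm_R$ and for $|z|=r_k$. The polynomial $p(z,\cdot)$ has exactly $k$
roots in the disc $|\mu|\le R+1$, and they can be matched with $b_1,\dots,b_k$
up to an error $C\sqrt\kappa$.
\end{lem}

\begin{proof}
We have $\|zu'\|\le\sqrt\kappa$ and $\|(zu'')^{-1}\|\le\sqrt\kappa$. So on the
disc, $\mu-A''-zu''$ has an inverse of norm $O(\sqrt\kappa)$. Its Schur
complement is $\mu-A'+E(\mu)$, with $E$ holomorphic and
$\|E\|\le C_1\sqrt\kappa$. For $0\le\tau\le1$, the matrix $\mu-A'+\tau E$ is
invertible at distance more than $C_1\sqrt\kappa$ from all $b_j$. By the
argument principle, each component of the union of the discs
$|\mu-b_j|\le2C_1\sqrt\kappa$ contains as many roots as eigenvalues.
\end{proof}

If $A\in\K(R,\delta)$, consecutive $b_j$ differ by at least $2\delta$. So for
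small $\kappa$ these roots are simple, and they form the branches of Theorem
\ref{cat}. The branches are numbered by decreasing real part, so they depend
only on the curve. The cycles $\gamma^{(k)}_j$ are odd, and
$I^{(k)}_j=b_j+O(\sqrt\kappa)$ because $I^{(k)}_j$ is the mean value of the
branch over the circle.

\begin{pro}\label{wkb}
If $\kappa$ is small enough in terms of $n,R,\delta$, then
$\rho_j=I^{(k)}_j+O(\ep)$ uniformly for $A\in\K(R,\delta)$.
\end{pro}

\begin{proof}
All constants in this proof depend only on $n,R,\delta$.

\textbf{The dominant subspace.} For an $(n-k)\times k$ matrix $X$ we have
\[
L(\mu)\binom1X=\binom{1}{\mathcal R_\mu X}\,u'^{-1}(\mu-A'-BX),
\]
where
\[
\mathcal R_\mu X=u''^{-1}\big((\mu-A'')X-B^\dagger\big)(\mu-A'-BX)^{-1}u'.
\]
Let $\mu$ have distance more than $\delta/8$ from all $b_j$, and let
$\|X\|\le\delta/16R$. Then $\|(\mu-A')^{-1}BX\|\le\frac12$ and
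$\|(\mu-A'-BX)^{-1}\|\le C/(1+|\mu|)$. It follows that
\[
\|\mathcal R_\mu X\|\le C\kappa\big(\|X\|+(1+|\mu|)^{-1}\big),\qquad
\|d_X\mathcal R_\mu\|\le C\kappa .
\]
For small $\kappa$, the map $\mathcal R_\mu$ is thus a $\frac12$-contraction of
this ball. Its fixed point $X(\mu)$ is holomorphic in $\mu$ and is
$O((1+|\mu|)^{-1})$. Put
\[
h(\mu,X)=\tr\log\big(1-(\mu-A')^{-1}BX\big),\qquad h(\mu)=h(\mu,X(\mu)).
\]
Then $h(\mu,X)$ is uniformly Lipschitz in $X$, and $h(\mu)=O((1+|\mu|)^{-2})$.

\textbf{The Riemann sum.} Let $x\in\R$ have distance at least $\delta/4$ from
all $b_j$. By Cauchy's estimates, $X(\mu)$ and $h(\mu)$ have total variation
$O(1)$ on the line $\re\mu=x$. Define $X_{-N}=0$ and
$X_{m+1}=\mathcal R_{\mu_m}X_m$. The ratio on the left of \eqref{prodformula} is
exactly $\exp\sum_{m=-N}^{N-1}h(\mu_m,X_m)$. The contraction property gives
\[
\|X_{m+1}-X(\mu_{m+1})\|\le\tfrac12\|X_m-X(\mu_m)\|+\|X(\mu_{m+1})-X(\mu_m)\|,
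\]
so $\sum_m\|X_m-X(\mu_m)\|=O(1)$, uniformly in $N$ and $\ep$. Comparing the sum
$\sum_mh(\mu_m)$ with an integral, we deduce from Proposition \ref{prod} that
\begin{equation}\label{szego}
\ep\log\prod_{a=1}^k
\left|\frac{e^{\rho_a/\ep}-e^{x/\ep}}{e^{b_a/\ep}-e^{x/\ep}}\right|=J(x)+O(\ep),
\qquad J(x)=\re\frac1{2\pi\ii}\int_{x-\ii\infty}^{x+\ii\infty}h(\mu)\,d\mu .
\end{equation}
In particular the product is nonzero for all such $x$. So every $\rho_a$ lies
within $\delta/4$ of some $b_j$.

Now let $x$ have distance at least $\delta/2$ from all $b_j$. Then \eqref{szego}
becomes
\[
\sum_a\max(\rho_a,x)-\sum_a\max(b_a,x)=J(x)+O(\ep).
\]
These $x$ form $k+1$ intervals, each of length at least $\delta$. On each of
them $J$ is constant, by Cauchy's theorem, and the left-hand side is affine with
integer slope. For small $\ep$ the slope must vanish. Thus equally many $\rho_a$
and $b_a$ lie below $x$, and so $|\rho_j-b_j|\le\delta/4$ for every $j$.
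Subtracting the identities at $x=b_j\pm\delta/2$ gives
\begin{equation}\label{rho}
\rho_j=b_j-\re\frac1{2\pi\ii}\oint_{|\mu-b_j|=\delta/2}h(\mu)\,d\mu+O(\ep).
\end{equation}

\textbf{Identification with the period.} Let $|\mu-b_j|=\delta/2$. The matrix
$L(\mu)$ preserves the graph of $X=X(\mu)$. It acts on this graph and on the
quotient by
\[
L'=u'^{-1}(\mu-A'-BX),\qquad L''=u''^{-1}(\mu-A'')+Xu'^{-1}B .
\]
We have $\|L'^{-1}\|\le Cu_k$. The fixed point equation gives
$\|Xu'^{-1}\|\le C/u_{k+1}$, so $\|L''\|\le C/u_{k+1}$. For small $\kappa$, the
circle $|z|=r_k$ therefore has the eigenvalues of $L'$ outside and those of
$L''$ inside. From $p=\det u\cdot\det(L'-z)\det(L''-z)$ we get
\[
\frac1{2\pi\ii}\oint_{|z|=r_k}\frac{\partial_\mu p}{p}\,\frac{dz}z
=\partial_\mu\log\det L'=\partial_\mu\log\det(\mu-A')+h'(\mu).
\]
Multiply by $\mu/2\pi\ii$ and integrate over $|\mu-b_j|=\delta/2$. On the left,
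integrating first in $\mu$ picks out the $j$-th branch and gives $I^{(k)}_j$. On
the right we get $b_j-\frac1{2\pi\ii}\oint h\,d\mu$. Together with \eqref{rho},
this proves the proposition.
\end{proof}

\section{Periods along the Isomonodromy Flow}\label{s4}

Let $\mathcal B$ be the set of pairs $(u,p)$ such that
\begin{itemize}
\item $p(z,\mu)$ is a real polynomial of degree $n$ with top homogeneous part
$\prod_j(\mu-u_jz)$;
\item the projective curve defined by $p$ is smooth, and $p(0,\mu)$ has $n$
distinct real roots.
\end{itemize}
We use $u$ and the lower order coefficients of $p$ as coordinates, and write
$|p-p'|$ for the distance between the latter. The curves
$\Sigma=\{p=0,\ z\ne0\}$ form a locally trivial family over $\mathcal B$. Each
is a connected compact Riemann surface with $2n$ real points removed, $n$ over
$z=0$ and $n$ over $z=\infty$.

\subsection{Real Periods as Local Coordinates}

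Choose locally a continuous basis of $H_1(\Sigma,\Z)$. Let $\mathcal P(u,p)$ be
the vector of the numbers $\re\oint_\gamma\omega$, where $\gamma$ runs over the
basis.

\begin{lem}\label{immersion}
For fixed $u$, the map $p\mapsto\mathcal P(u,p)$ is an immersion.
\end{lem}

\begin{proof}
A tangent vector is a real polynomial $\dot p$ of degree at most $n-1$. The
corresponding variation of $2\pi\ii\,\omega$ is
$\alpha=-\dot p\,dz/(z\,\partial_\mu p)$. The form $dz/\partial_\mu p$ is
holomorphic on the affine curve and has order $n-3$ at infinity. So $\alpha$ has
at most simple poles, located at the punctures, and its residues are real.

Suppose that the variation of $\mathcal P$ vanishes. Then the residues vanish,
so $\alpha$ is holomorphic on the compact curve, and all its periods are real.
Hence $\alpha=0$. Since $p$ is irreducible of degree $n$, this forces
$\dot p=0$.
\end{proof}

\subsection{An Adiabatic Invariant}

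From now on, $u(t)$ for $0\le t\le1$ is the straight segment from $u^0$ to
$u^1$. Let $(u(t),p(t))$ be a continuous path in $\mathcal B$. For small
$\eta>0$, the tube
\[
\mathcal T_\eta=\{(t,p):\ |p-p(t)|\le\eta\}
\]
is contractible and parametrizes points of $\mathcal B$. So we may transport a
homology basis over it and regard $\mathcal P$ as a function of $(t,p)$. For a
solution $A(t)$ of \eqref{iso}, we write $p_A(t)=p_{u(t),A(t)}$.

\begin{lem}\label{adiabatic}
There are $\eta,C>0$, independent of $\ep$, with the following property. If a
Hermitian solution of \eqref{iso} satisfies $(t,p_A(t))\in\mathcal T_\eta$ for
$0\le t\le t_1$, then
\[
|\mathcal P(t_1,p_A(t_1))-\mathcal P(0,p_A(0))|\le C\ep .
\]
\end{lem}

\begin{proof}
At any point of $\mathcal B$, a homology class $\gamma$ is represented by a loop
that avoids the ramification points of $z$. The same path in the $z$-plane lifts
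to a representative for all nearby points of $\mathcal B$. By compactness we can
divide $[0,1]$ into finitely many intervals, and shrink $\eta$, so that over
each interval each basis class is represented using one fixed path in the
$z$-plane. It is enough to treat one interval and one class.

Along the loop, $\mu$ is a simple eigenvalue of $H(z)=A+zu$. Choose a right
eigenvector $\psi$ and a left eigenvector $\phi$ that are smooth and periodic
along the loop, with $\phi\psi=1$. Set
\[
\chi(u,A)=\re\oint\phi\,d\psi .
\]
Another choice of $\psi$ changes the integral by an element of $2\pi\ii\Z$. So
$\chi$ is a well defined smooth function of $(u,A)$ wherever the loop is
defined. The polynomial $p_{u,A}$ determines $\|A\|$, so the pairs $(t,A)$ lying
over our piece of the tube form a compact set. On this set $\chi$ and
$\partial_u\chi$ are bounded.

By \eqref{lax} and first order perturbation theory, $\dot\mu=z\,\phi\dot u\psi$.
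Hence
\begin{equation}\label{dI}
\frac{d}{dt}\oint_\gamma\omega=-\frac{\ii}{2\pi}\oint\phi\dot u\psi\,dz .
\end{equation}
Next we differentiate $\chi$ along the vector field $V=\ii[W,A]$, with $u$
fixed. Since $VH=\ii[Q,H]$, we may take $V\psi=\ii Q\psi$ and
$V\phi=-\ii\phi Q$. Using $dQ=\dot u\,dz$, we find
\[
V\chi=\re\oint\big(-\ii\phi Q\,d\psi+\ii\phi\,d(Q\psi)\big)
=\re\Big(\ii\oint\phi\dot u\psi\,dz\Big).
\]
As $\dot A=V/2\pi\ep$, comparison with \eqref{dI} gives the exact identity
\[
\frac{d}{dt}\Big(\re\oint_\gamma\omega+\ep\chi\Big)=\ep\,\partial_u\chi\cdot\dot u .
\]
The lemma follows by integration.
\end{proof}

We call $(u(t),p(t))$ a \emph{level path} if $\mathcal P(t,p(t))$ is constant.

\begin{pro}\label{shadow}
Let $(u(t),p(t))$ be a level path and let $\eta>0$ be small. If $\ep$ and
$|p_A(0)-p(0)|$ are small enough, then the Hermitian solution $A(t)$ satisfies
$(t,p_A(t))\in\mathcal T_\eta$ for all $t\in[0,1]$. The real parts of its
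periods vary by $O(\ep)$, uniformly in $A(0)$.
\end{pro}

\begin{proof}
By Lemma \ref{immersion} and compactness, for small $\eta$ there are $c,C'>0$
such that
\[
c|p-p(t)|\le|\mathcal P(t,p)-\mathcal P(t,p(t))|\le C'|p-p(t)|
\quad\text{on }\mathcal T_\eta .
\]
As long as the solution stays in the tube, Lemma \ref{adiabatic} gives
\[
c|p_A(t)-p(t)|\le C\ep+C'|p_A(0)-p(0)| .
\]
If the right-hand side is less than $c\eta$, the solution never reaches the
boundary of the tube. The last assertion is Lemma \ref{adiabatic}.
\end{proof}

\subsection{Existence of Level Paths}

Let $\mathcal D(u,A)$ be the product of the discriminant of the projective curve
of $p_{u,A}$ and the discriminant of $p_{u,A}(0,\mu)$. It is a real polynomial
in $(u,A)$ that depends only on $p_{u,A}$. It is nonzero exactly when
$(u,p_{u,A})\in\mathcal B$. All sets in the next lemma are semialgebraic, and
all dimensions are real.

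\begin{lem}\label{codim}
For every $u$, the set of Hermitian $A$ with $\mathcal D(u,A)=0$ has dimension
at most $n^2-2$.
\end{lem}

\begin{proof}
The curve is smooth at infinity because the $u_j$ are distinct. If it has a
singular point with $z$ real, or if $p_{u,A}(0,\mu)$ has a multiple root, then
$A+zu$ has a multiple eigenvalue for some real $z$. Hermitian matrices with a
multiple eigenvalue have codimension three, so these $A$ form a set of dimension
at most $n^2-2$.

Now let $(z,\mu)$ be a singular point with $z\notin\R$, and put $T=\mu-A-zu$.
There are unit vectors $v,w$ with
\[
Tv=0,\qquad T^\dagger w=0,\qquad w^\dagger v=w^\dagger uv=0 .
\]
Indeed, if $T$ has corank one, its adjugate is a nonzero multiple of
$vw^\dagger$, and the last two equations say that $\partial_\mu p=\partial_zp=0$.
If the corank is larger, use the fact that two bilinear equations on
$\mathbb P^1\times\mathbb P^1$ have a common solution. Since $v^\dagger Av$ and
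$w^\dagger Aw$ are real, we also have
\begin{equation}\label{equal}
v^\dagger uv=\im\mu/\im z=w^\dagger uw .
\end{equation}

We claim that the possible pairs of lines $([v],[w])$ form a set of dimension at
most $4n-9$. If $v$ is an eigenvector of $u$, then $[w]$ lies in
$\mathbb P(v^\perp)$, on which $v^\dagger uv=w^\dagger uw$ is a nontrivial
equation. This gives dimension at most $2n-5\le4n-9$. Otherwise $n\ge3$, and the
pairs with $w\perp v$ and $w\perp uv$ form a connected real analytic manifold of
dimension $4n-8$. The equation $v^\dagger uv=w^\dagger uw$ is nontrivial on it,
as one sees from $v=(e_1+e_2)/\sqrt2$ and $w=e_3$. This proves the claim.

By \eqref{equal}, the point $(z,\mu)$ adds three parameters. These data
determine $Av$ and $Aw$, and so determine $A$ up to a Hermitian form on
$\{v,w\}^\perp$. The total dimension is at most $(4n-9)+3+(n-2)^2=n^2-2$.
\end{proof}

The next proof follows the principle that a measure preserving flow almost never
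meets a set of codimension two; compare \cite{Aizenman}.

\begin{pro}\label{exist}
Let $\K\subset\Herm_R$ be compact and let $\theta>0$. There is a measurable set
$E\subset\Herm_R$ with $\vol E\ge\vol\K-\theta$ such that, for each $A^0\in E$,
some level path joins $(u^0,p_{u^0,A^0})$ to $(u^1,p_{u^1,A^1})$ with
$A^1\in\K$.
\end{pro}

\begin{proof}
Write $\mathcal D(t,A)=\mathcal D(u(t),A)$, and let $d$ bound its degree in $t$.
By Lemma \ref{codim}, its zero set in $[0,1]\times\Herm_R$ has dimension at most
$n^2-1$. The projection of this set to $\Herm_R$ therefore has measure zero. So
the compact sets
\[
Y_\tau=\{A\in\Herm_R:\ \min_t|\mathcal D(t,A)|\le2\tau\}
\]
satisfy $\vol Y_\tau\to0$ as $\tau\to0$. Put
$G=|\partial_t\mathcal D|\cdot\mathbf 1_{|\mathcal D|\le2\tau}$. A nonconstant
polynomial of degree at most $d$ takes each value at most $d$ times, so
\[
\int_0^1G(t,A)\,dt\le4\tau d\cdot\mathbf 1_{Y_\tau}(A).
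\]

Consider a solution of \eqref{iso} that starts outside $Y_\tau$ and along which
$|\mathcal D|$ drops below $\tau$. By \eqref{slow}, it satisfies
$\int_0^1G(t,A(t))\,dt\ge\tau$. The flow preserves $\Herm_R$ and its measure, so
by Fubini's theorem
\[
\int_{\Herm_R}\int_0^1G(t,A(t))\,dt\,dA(0)
=\int_{\Herm_R}\int_0^1G(t,A)\,dt\,dA\le4\tau d\vol Y_\tau .
\]
The initial values of such solutions thus have measure at most
$4d\vol Y_\tau$, for every $\ep$.

Fix $\tau$ with $(1+4d)\vol Y_\tau\le\theta$. Let $E_m$ be the closed set of
initial values in $\Herm_R$ whose solution for $\ep=1/m$ satisfies
$|\mathcal D|\ge\tau$ throughout and ends in $\K$. Then
$\vol E_m\ge\vol\K-\theta$. The set $E$ of points that lie in infinitely many
$E_m$ obeys the same bound.

Let $A^0\in E$, and consider its solutions for those $m$ with $A^0\in E_m$. By
\eqref{slow}, the paths $p_A(t)$ are uniformly Lipschitz. Along a subsequence
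they converge uniformly to a path $p(t)$, and the end points $A(1)$ converge to
some $A^1\in\K$. The limit path lies in $\mathcal B$, because
$|\mathcal D|\ge\tau$ on it. Lemma \ref{adiabatic}, applied to a tube around
this path, shows in the limit $m\to\infty$ that $\mathcal P(t,p(t))$ is
constant.
\end{proof}

\section{Stokes Matrices and Periods}\label{s5}

\subsection{Proof of Theorem \ref{cat}}

The branches and the estimate $I^{(k)}_j=b^{(k)}_j+O(\sqrt\kappa)$ were obtained
after Lemma \ref{roots}. For $k<n$, formula \eqref{eig} is Proposition
\ref{wkb}. For $k=n$ we have $\rho^{(n)}_j=b^{(n)}_j=I^{(n)}_j$ exactly, by
Proposition \ref{basic}. For small $\kappa$ and $\ep$, the array
$(\rho^{(k)}_j)$ therefore has margin $\delta/2$. Lemma \ref{sing}, with
$q=e^{-\delta/4\ep}$, gives \eqref{minor}. \qed

\subsection{Proof of Theorem \ref{main}}

Put $u^0=u$, and fix $R\ge1$ and $\theta>0$. The array $(b^{(k)}_j)$ strictly
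interlaces outside a proper algebraic set. So we can choose $\delta\le\frac12$
such that $\K=\K(R,2\delta)$ has measure at least $\vol\Herm_R-\theta$.

Choose $u^1$ with $\kappa(u^1)\le\kappa_0(n,R+1,\delta)$, and so small that the
following holds.
\begin{itemize}
\item[$(*)$] If $A^1\in\K$, and $\tilde A$ is Hermitian with $p_{u^1,\tilde A}$
close enough to $p_{u^1,A^1}$, then $\tilde A\in\K(R+1,\delta)$.
\end{itemize}
This is possible by Lemma \ref{roots}. Indeed, $p(0,\cdot)$ determines the norm
of the matrix and the numbers $b^{(n)}_j$. For $k<n$, the $k$ smallest roots of
$p(r_k,\cdot)$ determine the numbers $b^{(k)}_j$ up to $O(\sqrt\kappa)$.

Let $E$ be the set given by Proposition \ref{exist}, and let $A^0\in E$. Take a
level path from $(u^0,p_{u^0,A^0})$ to $(u^1,p_{u^1,A^1})$ with $A^1\in\K$.
Transport the cycles of Theorem \ref{cat} from its end over a thin tube around
it. The family is real, so the transported classes $\gamma^{(k)}_j$ are odd, and
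their periods are real. These periods are constant along the level path, so they
strictly interlace at $A^0$. They then have a fixed positive margin on a small
neighbourhood $U$ of $A^0$.

Shrink $U$ so that Proposition \ref{shadow} applies. For $A\in U$ and small
$\ep$, let $A(t)$ be the solution of \eqref{iso} with $A(0)=A$. It stays in the
tube, so $A(1)\in\K(R+1,\delta)$ by $(*)$. Using isomonodromy, then Theorem
\ref{cat}, then Proposition \ref{shadow}, we obtain
\[
\rho^{(k)}_j(u^0,A,\ep)=\rho^{(k)}_j(u^1,A(1),\ep)
=I^{(k)}_j(u^1,A(1))+O(\ep)=I^{(k)}_j(u^0,A)+O(\ep),
\]
uniformly on $U$. This is \eqref{eig}, and \eqref{minor} follows from Lemma
\ref{sing}.

Let $\Omega_u$ be the union of all the neighbourhoods $U$, for all $R$ and
$\theta$. It is open. Its complement in $\Herm_R$ has measure at most $2\theta$
for every $\theta>0$, and hence has measure zero. \qed

\subsection{Proof of Corollary \ref{cor}}

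By \eqref{eig}, the array $I(u,A)=\lim_{\ep\to0}\rho(u,A,\ep)$ does not depend
on the choice of cycles. Let $\varphi$ be a bounded, uniformly continuous
function of arrays. The flow \eqref{iso} preserves $\rho$, the set $\Herm_R$ and
Lebesgue measure. So $\int_{\Herm_R}\varphi(\rho(u,A,\ep))\,dA$ is independent
of $u$. By dominated convergence, so is $\int_{\Herm_R}\varphi(I(u,A))\,dA$.
Letting $\kappa(u)\to0$ in Theorem \ref{cat}, and then $\delta\to0$, shows that
this integral equals $\int_{\Herm_R}\varphi(b(A))\,dA$.

The image of Lebesgue measure under $A\mapsto b(A)$ is absolutely continuous,
and its support is the cone of interlacing arrays \cite{GS}. This proves (1). It
also shows that, for almost every $A$, the numbers $I^{(k)}_j$ are linearly
independent over $\mathbb Q$.

The minor $\Delta^{(k)}_i$ is an affine function of the entry $S_{ik}$, with
coefficient $\Delta^{(k-1)}_{i-1}$ (equal to $1$ if $i=1$). Its other entries
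$S_{ac}$ have $a\le i$ and $c\le k$. By induction, every entry of $S$ is a
rational function of these minors. So $f$ is a ratio of two nonzero polynomials
in the $\Delta^{(k)}_i$. By \eqref{minor} and the linear independence, distinct
monomials have distinct exponential growth rates. In each polynomial one
monomial therefore dominates. Hence $\ep\log|f(S)|$ tends to an integer
combination of the numbers $\frac12I^{(k)}_j$, which proves (2). \qed

\begin{thebibliography}{99}

\bibitem{Aizenman} M.~Aizenman, A sufficient condition for the avoidance of sets
by measure preserving flows in $\R^n$, \emph{Duke Math. J.} 45 (1978).

\bibitem{ALL} A.~Alekseev, J.~Lane and Y.~Li, The $U(n)$ Gelfand--Zeitlin system
as a tropical limit of Ginzburg--Weinstein diffeomorphisms,
\emph{Philos. Trans. Roy. Soc. A} 376 (2018).

\bibitem{ANXZ} A.~Alekseev, A.~Neitzke, X.~Xu and Y.~Zhou, WKB asymptotics of
Stokes matrices, spectral curves and rhombus inequalities,
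\emph{Comm. Math. Phys.} 405 (2024), arXiv:2403.17906.

\bibitem{APS} A.~Alekseev, M.~Podkopaeva and A.~Szenes, A symplectic proof of
the Horn inequalities, \emph{Adv. Math.} 318 (2017).

\bibitem{Balser} W.~Balser, \emph{Formal Power Series and Linear Systems of
Meromorphic Ordinary Differential Equations}, Springer, 2000.

\bibitem{Berry} M.~V.~Berry, Quantal phase factors accompanying adiabatic
changes, \emph{Proc. Roy. Soc. London A} 392 (1984).

\bibitem{Boalch} P.~Boalch, Stokes matrices, Poisson Lie groups and Frobenius
manifolds, \emph{Invent. Math.} 146 (2001).

\bibitem{GMN} D.~Gaiotto, G.~W.~Moore and A.~Neitzke, Spectral networks,
\emph{Ann. Henri Poincar\'e} 14 (2013).

\bibitem{GS} V.~Guillemin and S.~Sternberg, The Gelfand--Cetlin system and
quantization of the complex flag manifolds, \emph{J. Funct. Anal.} 52 (1983).

\bibitem{JMU} M.~Jimbo, T.~Miwa and K.~Ueno, Monodromy preserving deformation of
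linear ordinary differential equations with rational coefficients I,
\emph{Physica D} 2 (1981).

\bibitem{KNPS} L.~Katzarkov, A.~Noll, P.~Pandit and C.~Simpson, Harmonic maps to
buildings and singular perturbation theory, \emph{Comm. Math. Phys.} 336 (2015).

\bibitem{Krichever} I.~Krichever, Isomonodromy equations on algebraic curves,
canonical transformations and Whitham equations, \emph{Mosc. Math. J.} 2 (2002).

\bibitem{Simpson} C.~Simpson, \emph{Asymptotic Behavior of Monodromy}, Lecture
Notes in Math. 1502, Springer, 1991.

\bibitem{Takasaki} K.~Takasaki, Spectral curves and Whitham equations in
isomonodromic problems of Schlesinger type, \emph{Asian J. Math.} 2 (1998).

\bibitem{TX} Q.~Tang and X.~Xu, Stokes phenomenon and Yangians,
arXiv:2501.17516.

\bibitem{Xu} X.~Xu, Closure of Stokes matrices I: caterpillar points and
applications, arXiv:1912.07196.

\bibitem{Xu26} X.~Xu, On a factorization of Stokes matrices at a third order
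pole via isomonodromy deformation, arXiv:2611.41194.

\end{thebibliography}

\end{document}
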